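# A short proof that determinization of min-plus automata is decidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Almagor, Arbel and Sheinvald proved that one can decide whether a min-plus weighted automaton has a deterministic equivalent. They later simplified their argument and obtained a primitive recursive bound. We give a self-contained proof of a few pages. It consists of a reduction to an inequality about matrix products, four lemmas, and an induction on rank. The proof also places the problem in EXPSPACE.

## 1. Introduction

Let $\mathbb Z_\infty=\mathbb Z\cup\{\infty\}$. A *min-plus automaton* $\mathcal A$ has a finite state set $Q$, a row vector $\alpha$, a column vector $\beta$, and a matrix $\mu(a)$ for each letter $a$ of a finite alphabet. All entries lie in $\mathbb Z_\infty$. The automaton computes
$$f(a_1\cdots a_k)=\alpha\,\mu(a_1)\cdots\mu(a_k)\,\beta,$$
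with products taken in the $(\min,+)$ semiring. It is *deterministic* if $\alpha$ and each row of each $\mu(a)$ have at most one finite entry. It is *determinizable* if some deterministic automaton computes $f$.

**Previous results.** Determinizability was shown decidable for unambiguous automata by Mohri [10], for finitely ambiguous automata by Klimann, Lombardy, Mairesse and Prieur [8], and for polynomially ambiguous automata by Kirsten and Lombardy [7]. Almagor, Arbel and Sheinvald [1] settled the general case, and also proved PSPACE-hardness.

**Theorem 1** ([1])**.** *It is decidable whether a min-plus automaton is determinizable.*

In [2] the same authors simplified the proof and showed that the problem is primitive recursive. To my knowledge, that is the simplest proof and the best upper bound so far. Both proofs use an augmented automaton, nested alphabets of cactus and rebase letters, separate analyses of charge and potential, witnesses of nondeterminizability, and a zooming argument that untangles runs.

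**What is new.** Sections 2 and 3 prove Theorem 1 without this machinery and without using any result from the literature. We never describe a witness of nondeterminizability. We assume that the automaton is determinizable and deduce that a certain set of limit matrices is closed under products. This set defines a subadditive function, and a single induction bounds that function explicitly.

Section 4, which is not needed for Theorem 1, counts the rounds of the induction more carefully. It gives what appears to be the first elementary upper bound.

**Theorem 2.** *Determinizability is in EXPSPACE, even with weights in binary. A determinizable automaton with $n$ states and finite weights in $[-W,W]$ has a deterministic equivalent with at most $(W+2)^{2^{\mathrm{poly}(n)}}$ states.*

In [1], both the input automaton and its deterministic equivalent have one initial state, of weight $0$, and all final weights $0$. Our proof covers that convention as well as the general one above.

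**Borrowed ideas.** Measuring weights relative to one run, and pumping entries to $\infty$, come from [1]. Our function $u$ was suggested by the potential of [1]. The truncated subset construction of Section 2 is standard [3, 10].

Limits of min-plus matrices, and induction on the ideals of a finite semigroup, come from the work of Leung [9], Simon [12] and Kirsten [6] on Hashiguchi's limitedness theorem [4]. The separation of small and large entries in Lemma 7 is in the style of Rackoff [11]. Section 4 was suggested by Jecker's quadratic bound on chains of regular $\mathcal D$-classes of Boolean matrices [5], and uses fooling sets from communication complexity.

## 2. Reduction to a statement about matrices

Fix a set $Q$ with $n$ elements. A *matrix* is a map $M:U\times U'\to\mathbb Z_\infty$, where $U,U'\subseteq Q$ are nonempty. The pair $(U,U')$ is its *shape*. The min-plus product $MN$ is defined when the column set of $M$ equals the row set of $N$.

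The $(p,q)$ entry of $N_1\cdots N_k$ is thus the least weight $\sum_i N_i(s_{i-1},s_i)$ of a *path* $p=s_0,\dots,s_k=q$. Paths always have finite weight. A *subproduct* is a product $N_i\cdots N_j$ with $i\le j$. We write:

- $\ell(M)$ for the least entry of $M$;
- $\|M\|$, the *norm*, for the largest absolute value of a finite entry;
- $[M]$, the *support*, for the set of positions of finite entries;
- $M+c$ for $M$ with the integer $c$ added to every entry;
- $M_{\le R}$ for $M$ with every entry greater than $R$ replaced by $\infty$.

Clearly $\ell(MN)\ge\ell(M)+\ell(N)$. Let $S$ be a set of matrices closed under all defined products, and let $B\in\mathbb N$. Call $S$ *$B$-additive* if $\ell$ is finite on $S$ and
$$\ell(MN)\le \ell(M)+\ell(N)+B \tag{1}$$
whenever $M,N\in S$ and $MN$ is defined.

**Theorem 3.** *There is a computable function $B(n,W)$ with the following property. If $S$ is generated by matrices of norm at most $W$ and is $B$-additive for some $B$, then $S$ is $B(n,W)$-additive.*

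We first deduce Theorem 1 from Theorem 3.

**Marking the automaton.** We may assume that $f$ is not identically $\infty$. Delete the states that lie on no accepting run. Add states $\iota,\tau$ and letters $\rhd,\lhd$. For each old state $q$, add a $\rhd$-transition $\iota\to q$ of weight $\alpha(q)$ and a $\lhd$-transition $q\to\tau$ of weight $\beta(q)$. From now on $\mathcal A$ is this *marked* automaton, with $n$ states and finite weights in $[-W,W]$, and all runs start at $\iota$.

Let $g(x)$ be the least weight of a run on the word $x$, and let $U_x$ be the set of states in which runs on $x$ end. Then $f(w)=g(\rhd w\lhd)$. Call $x$ *viable* if $g(x)<\infty$. The viable words are exactly the prefixes of the words $\rhd w\lhd$ with $f(w)<\infty$.

For viable $xy$ with $y$ nonempty, let $M_{x,y}$ be the restriction of $\mu(y)$ to $U_x\times U_{xy}$. It depends only on $U_x$ and $y$. Hence every defined product of two such matrices has the form
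$$M_{x,y}M_{xy,z}=M_{x,yz}.$$
The set $S$ of all these matrices is therefore closed under products. It is generated by the matrices $M_{x,a}$ with $a$ a letter, which have norm at most $W$.

**The candidate automaton.** Define a deterministic automaton $\mathcal D_B$ whose states are vectors in $\{0,\dots,B,\infty\}^Q$. The initial vector is $0$ at $\iota$ and $\infty$ elsewhere. For a state $c$ and a letter $a$, let $m$ be the least entry of $c\mu(a)$. If $m<\infty$, there is an $a$-transition of weight $m$ from $c$ to $(c\mu(a)-m)_{\le B}$.

Let $g_B(x)$ be the weight of the run of $\mathcal D_B$ on $x$, or $\infty$ if there is none. If this run ends in $c$, then by induction each finite number $g_B(x)+c(q)$ is the weight of a run of $\mathcal A$ on $x$ ending in $q$. Since $c$ has a zero entry, $g_B\ge g$.

**Proposition 4.**

- (a) *If $\mathcal A$ is determinizable, then $S$ is $B$-additive for some $B$.*
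- (b) *If $S$ is $B$-additive, then $g_B=g$.*
- (c) *If $g_B=g$, then $\mathcal A$ is determinizable.*

*Proof.* (a) Take a deterministic automaton $\mathcal D$ for $f$, mark it in the same way, and let $h(x)$ be the weight of its run on $x$. The two automata have the same viable words, and $g=h$ on words $\rhd w\lhd$. Below, $O(1)$ denotes a quantity bounded in terms of $\mathcal A$ and $\mathcal D$.

An optimal run of $\mathcal A$ on a viable word $x$ can be extended to $\tau$ by a word $z$ of bounded length. So
$$h(x)\le h(xz)+O(1)=g(xz)+O(1)\le g(x)+O(1).$$
By symmetry, $g=h+O(1)$ on viable words.

Given a viable $x$, choose $x'$ of bounded length with $U_{x'}=U_x$ that leads to the same state of $\mathcal D$. Then
$$\ell(M_{x,y})=\ell(M_{x',y})=g(x'y)+O(1)=h(x'y)+O(1)=h(xy)-h(x)+O(1).$$
Applying this to $M_{x,y}$, $M_{xy,z}$ and $M_{x,yz}$ gives (1) for some $B$.

(b) Fix a viable word $w$ and an optimal run on it. For a prefix $x$ of $w$, let $q_x$ and $\rho_x$ be the state and the weight of this run after $x$. If $w=xy$ with $x,y$ nonempty, then
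$$\rho_x+\ell(M_{x,y})\le g(w)=\ell(M_{\varepsilon,x}M_{x,y})\le g(x)+\ell(M_{x,y})+B.$$
So $\rho_x\le g(x)+B\le g_B(x)+B$, and this also holds for $x=w$.

It follows by induction on $x$ that $\mathcal D_B$ reaches a vector $c$ with $c(q_x)\le\rho_x-g_B(x)$. Indeed, each transition preserves this inequality before truncation, and the truncation spares the entry because the right side is at most $B$. Taking $x=w$ gives $g_B(w)\le g(w)$.

(c) Turn the $\rhd$-transition of $\mathcal D_B$ into an initial weight and its $\lhd$-transitions into final weights. Under the convention of [1] we have $g(\rhd)=0$ and $g(\rhd w\lhd)=g(\rhd w)$, so on reachable states these weights are all $0$. ∎

**Proof of Theorem 1.** Let $B=B(n,W)$. By Theorem 3 and Proposition 4, $\mathcal A$ is determinizable if and only if $g_B=g$.

To test this, form the product graph of $\mathcal A$ and $\mathcal D_B$. Give each edge its weight in $\mathcal A$ minus its weight in $\mathcal D_B$. Since $g_B\ge g$, equality fails exactly when some path from the initial vertex has negative weight, or ends where $\mathcal A$ can read a letter that $\mathcal D_B$ cannot. This is a shortest-path problem in a finite graph. ∎

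## 3. Proof of Theorem 3

Fix $S$ as in Theorem 3. We define a subadditive function $u\ge\ell$ and bound $u-\ell$ on $S$ in terms of $n$ and $W$. Throughout, $K$ and $R$ are natural numbers, and
$$C=2^{5n^2},\qquad \gamma=(6n^2)^{n^2}.$$

### 3.1 Limits and the function $u$

Give $\mathbb Z_\infty$ the metric $|2^{-x}-2^{-y}|$. A sequence converges when it is eventually constant or tends to $+\infty$. Matrices of a fixed shape converge entrywise. Products and $\ell$ are continuous, and every sequence of matrices that is bounded below has a convergent subsequence.

Let $T$ be the set of matrices that have a finite entry and are limits of matrices $M+c$, with $M\in S$ and $c\in\mathbb Z$. Then $T$ is closed under adding constants, and under limits that have a finite entry. Inequality (1) survives both operations, so a product of two members of $T$ has a finite entry. Hence **$T$ is closed under products**. This is our only use of the unknown constant $B$.

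For $M\in T$ define
$$u(M)=\min_{Z}\ \max_{(p,q)\in[Z]}M(p,q),$$
where $Z$ ranges over the members of $T$ with the shape of $M$. For matrices in $T$:

- **(U1)** $\ell(M)\le u(M)\le\|M\|$, and $u(M+c)=u(M)+c$.
- **(U2)** $u(MN)\le u(M)+u(N)$.
- **(U3)** $u$ is monotone in the entries, and $u(M_{\le R})=u(M)$ if $R\ge u(M)$.

For the upper bound in (U1), take $Z=M$. For (U2), let $Z$ and $Z'$ attain $u(M)$ and $u(N)$, and use $ZZ'\in T$. The rest is immediate.

A *chain* is a sequence $N_1,\dots,N_k$ in $T$ whose product is defined, together with states $q_0,\dots,q_k$ such that
$$N_i(q_{i-1},q_i)\le0\quad\text{for all }i.$$
Any product $M$ of members of $T$ can be *normalized*: choose a path of weight $\ell(M)$, and subtract from each factor the entry that this path uses. This gives a chain with product $M-\ell(M)$ and at most doubles the norm of each factor. So our task is to bound $u$ on products of chains.

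### 3.2 Rank and smooth chains

For a set $G$ of rows of $M$, let
$$G\cdot M=\{q:(p,q)\in[M]\text{ for some }p\in G\}.$$
Let $\operatorname{Im}M$ be the family of all sets $G\cdot M$, and define the *rank* $\operatorname{rk}M=|\operatorname{Im}M|\le2^n$. The family $\operatorname{Im}(MN)$ is contained in $\operatorname{Im}N$, and it is the image of $\operatorname{Im}M$ under $G\mapsto G\cdot N$. Therefore
$$\operatorname{rk}(MN)\le\min(\operatorname{rk}M,\operatorname{rk}N).\tag{2}$$

A nonempty chain is *smooth* if its members and its product all have the same rank. By (2), every consecutive part of a smooth chain is smooth.

In a smooth chain, the *colour* of position $i\ge1$ consists of $q_i$, the shape of $N_i$, and the supports $[N_i]$ and $[N_1\cdots N_i]$. There are at most $n4^n4^{n^2}\le C$ colours.

If $i<j$ have the same colour, call $N_i,\dots,N_j$ a *loop*, and write
$$X=N_i,\qquad V=N_{i+1}\cdots N_j.$$
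The matrix $V$ is square, and
$$G\cdot V=G\ \text{ for all }G\in\operatorname{Im}X,\qquad\text{hence}\qquad [XV^m]=[X]\ \text{ for all }m\ge0.\tag{3}$$
To see this, let $P=N_1\cdots N_i$. Since $[PV]=[P]$, the matrix $V$ fixes every member of $\operatorname{Im}P$. Moreover $\operatorname{Im}P\subseteq\operatorname{Im}X$, and smoothness makes these families equal.

The next lemma assumes nothing about the norms in the interior of the loop.

**Lemma 5.** *Consider a loop with $\|N_i\|,\|N_j\|\le K$.*

- (a) *If $(XV)(p,q)>3K$, then $(XV^m)(p,q)\ge m-K$ for all $m\ge1$.*
- (b) $u(XV)\le3K$.

*Proof.* (a) Write $V=YZ$ with $Z=N_j$, where $Y$ is the identity matrix if $j=i+1$. Since $[Z]=[X]$, (3) gives $[XV^h]=[X]$ and $[ZV^h]=[Z]$ for all $h\ge0$.

Take a path from $p$ to $q$ through $X(YZ)^m$. Consider any of its $m$ steps through $Y$, say from $p'$ to $q'$. The part of the path before this step shows that $(p,p')\in[X]$. The part after it shows that $(q',q)\in[Z]$. Hence
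$$3K<(XYZ)(p,q)\le K+Y(p',q')+K,$$
so this step weighs at least $K+1$. Each of the other $m+1$ steps weighs at least $-K$. The total is at least $m(K+1)-(m+1)K=m-K$.

(b) Since $q_i=q_j$, we have $X(q_{i-1},q_i)\le0$ and $V(q_i,q_i)\le0$. Thus $\ell(XV^m)\le0$. A subsequence of the nonnegative matrices $XV^m-\ell(XV^m)$ converges. Its limit has a zero entry, so it lies in $T$. By (a), this limit is $\infty$ wherever $XV$ exceeds $3K$. Use it in the definition of $u(XV)$. ∎

**Lemma 6.** *Let $N_1,\dots,N_k$ be a smooth chain with product $M$.*

- (a) *If each $N_i$ satisfies $\|N_i\|\le K$ or $u(N_i)\le0$, then $u(M)\le3CK$.*
- (b) *If each $N_i$ satisfies $\|N_i\|\le K$, then $u(M)\le\ell(M)+6CK$.*

*Proof.* (a) Call position $i$ *small* if $\|N_i\|\le K$. Cut the chain into segments from left to right. If the current position $i$ is not small, cut off $N_i$ alone. This segment has $u\le0$. If $i$ is small, cut off $N_i,\dots,N_j$, where $j\ge i$ is the last small position with the colour of $i$. This segment has $u\le3K$, by (U1) or Lemma 5(b).

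Each colour starts at most one segment of the second kind. Now apply (U2).

(b) Normalize the product, which changes no support, and apply (a) with $2K$. ∎

### 3.3 Deleting large entries

**Lemma 7.** *Let $K\ge7C$. Let $N_1,\dots,N_k$ be a smooth chain with product $M$. Suppose that all $\|N_i\|\le K$, and that all entries of all subproducts are at least $-K$. Then there is $R\in[K,K^\gamma]$ such that $M_{\le R}\in T$, and either $M_{\le R}=M$ or $\operatorname{rk}M_{\le R}<\operatorname{rk}M$.*

*Proof.* Put $R_j=K^{(6n^2)^j}$. One of the $n^2+1$ disjoint intervals $(R_j,R_{j+1}]$ with $0\le j\le n^2$ contains no entry of $M$. Let $R$ be its left endpoint. We obtain $M_{\le R}$ as a limit, by pumping loops that leave the entries up to $R$ unchanged.

*Choosing the loops.* Let $d_0$ be the zero row vector and $E_0=\min(3R,I)$, where $I$ is the min-plus identity matrix and minima are entrywise. Define
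$$d_i=\min(0,\,d_{i-1}N_i),\qquad E_i=\min(3R,\,E_{i-1}N_i).$$
For any sequence of matrices, induction on $i$ shows two things. First, $d_i(q)$ is the minimum of $0$ and the entries in column $q$ of the subproducts ending at $i$. Second,
$$E_i(p,q)=\min\bigl((N_1\cdots N_i)(p,q),\ 3R+d_i(q)\bigr).\tag{4}$$

In our chain, the entries of $d_i$ and $E_i$ therefore lie in $[-K,3R]$. Refine the colour of position $i$ by adding the pair $(d_i,E_i)$. The number of refined colours is at most
$$C(4R+1)^{n^2+n}\le CR^{4n^2}=:L.$$
Note that $3KL\le R^{6n^2}$.

Cut the chain from left to right, each time going from the current position to the last position with the same refined colour. This gives at most $L$ segments, each a single matrix or a loop. Replace every loop $XV$ by $XV^m$, and let $M_m\in T$ be the product of the resulting *pumped* sequence.

The pair $(d_i,E_i)$ is determined by the previous pair and $N_i$, and each $V$ returns it to its starting value. So the pumped sequence visits only pairs of the original chain, and it ends with the same pair. It follows that all its subproducts have entries at least $-K$. It also follows, by (4), that
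$$\min(M_m,2R)=\min(M,2R).\tag{5}$$

*The limit.* If $M(p,q)\le R$, then $M_m(p,q)=M(p,q)$ by (5).

Otherwise $M(p,q)>R^{6n^2}\ge3KL$. Take any path from $p$ to $q$ through the pumped sequence. Some segment is entered at a state $p'$ and left at a state $q'$ such that the $(p',q')$ entry of the *unpumped* segment exceeds $3K$, since otherwise $M(p,q)\le3KL$. This segment cannot be a single matrix, whose finite entries are at most $K$. So it is a loop, and by Lemma 5(a) the path weighs at least $m-K$ on it. The path weighs at least $-K$ on each other segment. Hence $M_m(p,q)\ge m-KL$.

Thus $M_m\to M_{\le R}$. The $(q_0,q_k)$ entry of this limit is at most $0$, so $M_{\le R}\in T$.

*The rank.* For each loop, the powers of $V$ are bounded below. Pass to a subsequence along which, for every loop, $V^{m-1}$ converges to some $V_\infty$. Then $M_{\le R}$ is the product obtained by replacing each loop $XV$ by $XV_\infty V$.

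Suppose that $\operatorname{rk}M_{\le R}\ge\operatorname{rk}M$. For a loop $N_i,\dots,N_j$, consider the map $\theta(G)=G\cdot V_\infty V$ on $\operatorname{Im}X$. Its range is
$$\operatorname{Im}(XV_\infty V)\subseteq\operatorname{Im}N_j=\operatorname{Im}X.$$
By (2), the range has at least $\operatorname{rk}M_{\le R}\ge\operatorname{rk}X$ members. So $\theta$ is a permutation.

Also $[V_\infty V]\subseteq[V^m]$ for some $m$, so (3) gives $\theta(G)\subseteq G$. A permutation preserves $\sum_G|G|$, so $\theta$ is the identity. Hence $[XV_\infty V]=[X]=[XV]$ for every loop. Therefore $[M_{\le R}]=[M]$, which means that $M_{\le R}=M$. ∎

### 3.4 Induction on the rank

We would like to replace each smooth stretch of a chain by one matrix of bounded norm. The obstacle is that the path $q_0,q_1,\dots$ may be far from optimal on a stretch, whose product then has very negative entries. We therefore allow the norm to be large when $u$ is very negative. This is harmless, because Lemma 6(a) needs no norm bound on factors with $u\le0$.

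Let $\varphi:\mathbb N\to\mathbb N$ be nondecreasing, with $\varphi(t)>t$ for all $t$. Call $N\in T$ *$\varphi$-tame* if
$$\|N\|\le\varphi\bigl(\max(0,-u(N))\bigr).$$
Put
$$b=3C\varphi(0),\qquad \varphi^+(t)=2\bigl(7C\,\varphi(t+3b)\bigr)^\gamma.$$
Then $\varphi^+$ is again nondecreasing, with $\varphi^+(t)>t$. A $\varphi$-tame matrix has $u\le0$ or norm at most $\varphi(0)$. So Lemma 6(a) gives
$$u(M)\le b\quad\text{if }M\text{ is the product of a smooth chain of }\varphi\text{-tame matrices.}\tag{6}$$

**Lemma 8.** *Let $N_1,\dots,N_k,N$ be a chain of $\varphi$-tame matrices that is not smooth. Suppose that $N_1,\dots,N_k$ is smooth, with product $M$. Then for some $R\ge0$, the matrix $M_{\le R}N$ lies in $T$, is $\varphi^+$-tame, and has rank less than $\max(\operatorname{rk}N_1,\operatorname{rk}N)$.*

*Proof.* Let $t=\max(0,-u(M)-u(N))$, and let $Y$ be any subproduct of $N_1,\dots,N_k$. Apply (6) to the parts of this smooth chain before and after $Y$, where present, and to $N$ alone. With (U2), this gives
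$$-t\le u(M)+u(N)\le u(Y)+3b.$$
Likewise $-t\le b+u(N)$. By tameness, $N$ and all the $N_i$ have norm at most $K_1=\varphi(t+3b)$. Lemma 6(b) now gives
$$\ell(Y)\ge-(t+3b)-6CK_1\ge-7CK_1.$$
So Lemma 7 applies with $K=7CK_1$. Let $R$ be the threshold it provides. Then $M_{\le R}N\in T$.

Since $R\ge K\ge b\ge u(M)$, properties (U2) and (U3) give $u(M_{\le R}N)\le u(M)+u(N)$. Hence $\max(0,-u(M_{\le R}N))\ge t$. On the other hand,
$$\|M_{\le R}N\|\le R+K_1\le2K^\gamma=\varphi^+(t).$$
So $M_{\le R}N$ is $\varphi^+$-tame.

If $M_{\le R}\ne M$, then $\operatorname{rk}(M_{\le R}N)<\operatorname{rk}M=\operatorname{rk}N_1$ by Lemma 7 and (2). If $M_{\le R}=M$, then $\operatorname{rk}(MN)<\max(\operatorname{rk}M,\operatorname{rk}N)$, since otherwise (2) would make the whole chain smooth. ∎

**Proof of Theorem 3.** One *round* transforms a nonempty chain of $\varphi$-tame matrices as follows.

1. While what remains of the chain is neither empty nor smooth, cut off its longest smooth prefix together with the next matrix.
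2. Replace each group so obtained by the matrix $M_{\le R}N$ of Lemma 8.
3. Discard the smooth remainder, if there is one.

Truncation keeps nonpositive entries, so the result is a chain, possibly empty, whose states are those at the group boundaries. Its members are $\varphi^+$-tame, and each has rank less than the largest rank in the old chain. Since $MN\le M_{\le R}N$ entrywise, (U2), (U3) and (6) give
$$u(\text{old product})\le u(\text{new product})+3C\varphi(0),$$
where an empty chain counts as $0$.

Now let $M\in S$. Write $M$ as a product of generators and normalize it. The resulting chain has product $M-\ell(M)$, and its members are $\varphi_0$-tame for
$$\varphi_0(t)=t+2W+1.$$
Put $\varphi_{s+1}=\varphi_s^+$. The largest rank falls in each round, so the chain is empty after at most $r=2^n$ rounds. Therefore
$$u(M)-\ell(M)\le3C\sum_{s<r}\varphi_s(0).$$
Define
$$B(n,W)=6C\sum_{s<r}\varphi_s(0).\tag{7}$$
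This number is computable from $n$ and $W$. For $M,N\in S$ with $MN$ defined,
$$\ell(MN)\le u(MN)\le u(M)+u(N)\le\ell(M)+\ell(N)+B(n,W).\qquad∎$$

This completes the proof of Theorem 1.

## 4. The EXPSPACE bound

We show that the same procedure ends within $3n^2$ rounds.

Let $A$ be a matrix with a finite entry. The *pattern* of a nonempty family of pairs $(p_h,q_h)\in[A]$, $h\in H$, is the reflexive relation
$$\Pi=\{(h,h'):(p_h,q_{h'})\in[A]\}.$$
The family is a *fooling set* if $\Pi$ is antisymmetric. In that case the $p_h$ are distinct, so $|H|\le n$. Let $\sigma(A)$ be the maximum of $|H^2\setminus\Pi|$ over all fooling sets. Then $0\le\sigma(A)<n^2$.

**Lemma 9.** *Let $A=A_1\cdots A_k$ have a finite entry.*

- (a) *We have $\sigma(A)\le\sigma(A_i)$ for all $i$.*
- (b) *If equality holds for all $i$, then $\operatorname{rk}(A_iA_{i+1}A_{i+2})\le\operatorname{rk}A$ for $1\le i\le k-2$.*

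*Proof.* Take an optimal fooling set for $A$, with pattern $\Pi$. For each $h$ choose a path $p_h=s^h_0,\dots,s^h_k=q_h$. For $i\le j$, the pairs $(s^h_{i-1},s^h_j)$ form a fooling set for $A_i\cdots A_j$ whose pattern is contained in $\Pi$. This proves (a).

Under the hypothesis of (b), part (a) shows that all subproducts have the same value of $\sigma$. So all these fooling sets are optimal and have pattern exactly $\Pi$. Consequently every $(p,q)\in[A_i]$ *crosses* some path $h$, meaning that both $(p,s^h_i)$ and $(s^h_{i-1},q)$ lie in $[A_i]$. Otherwise, adding $(p,q)$ would give a better fooling set.

We claim that $(p,q)\in[A_iA_{i+1}A_{i+2}]$ if and only if there is $(h,h')\in\Pi$ with
$$(p,s^h_i)\in[A_i]\quad\text{and}\quad(s^{h'}_{i+1},q)\in[A_{i+2}].$$
The condition is sufficient because the pattern in $A_{i+1}$ is $\Pi$. Conversely, take a path $p,p',q',q$. Let its first step cross $h$ and its last step cross $h'$. Then the two displayed conditions hold, and the path $s^h_{i-1},p',q',s^{h'}_{i+2}$ shows that $(h,h')\in\Pi$.

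Thus $[A_iA_{i+1}A_{i+2}]$ is a composition of three relations with middle factor $\Pi$. In turn, $\Pi$ is a composition with middle factor $[A]$. Rank and inequality (2) make sense for arbitrary finite relations, so
$$\operatorname{rk}(A_iA_{i+1}A_{i+2})\le\operatorname{rk}\Pi\le\operatorname{rk}A.\qquad∎$$

**Proof of Theorem 2.** *The number of rounds.* The proof of Lemma 7 expresses $M_{\le R}$ as a product whose first factor is $N_1$. So every matrix created in a round has the form $(N_1Y)N$, where $N_1$ and $N$ belong to the previous chain. By Lemma 8, its rank is less than $\max(\operatorname{rk}N_1,\operatorname{rk}N)$.

Suppose that all members of the current chain have $\sigma\le v$. By Lemma 9(a), after one round each member is a product of two matrices with $\sigma\le v$. After two rounds it is a product of four such matrices. A matrix created in the third round therefore has the form
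$$A=A_1A_2A_3(A_4Y)A_5A_6A_7A_8,$$
where $N_1=A_1\cdots A_4$, $N=A_5\cdots A_8$, and all eight factors have $\sigma\le v$.

If $\sigma(A)=v$, then Lemma 9(b) and (2) give
$$\operatorname{rk}N_1\le\operatorname{rk}(A_1A_2A_3)\le\operatorname{rk}A,\qquad \operatorname{rk}N\le\operatorname{rk}(A_5A_6A_7)\le\operatorname{rk}A,$$
which is a contradiction. So the largest value of $\sigma$ falls every three rounds, and we may take $r=3n^2$ in (7).

*The size of $B$.* Put
$$a_0=2W+14C,\quad e_0=1,\qquad a_{s+1}=a_s^{2e_s},\quad e_{s+1}=2\gamma e_s.$$
We claim that $\varphi_s(t)\le(a_s+t)^{e_s}$. This is clear for $s=0$. If it holds for $s$, then $a_s+9C\varphi_s(0)\le a_{s+1}$, and so
$$\varphi_{s+1}(t)\le\bigl(14C\,(a_{s+1}+t)^{e_s}\bigr)^\gamma\le(a_{s+1}+t)^{e_{s+1}}.$$
In particular,
$$\varphi_s(0)\le a_{s+1}=a_0^{\,2^{s+1}(2\gamma)^{s(s+1)/2}}.$$
With $r=3n^2$, formula (7) gives $B=B(n,W)\le(W+2)^{2^{\mathrm{poly}(n)}}$, and $B$ can be computed in exponential time. The automaton $\mathcal D_B$ has at most $(B+2)^n$ states, which proves the size bound.

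*The space bound.* The product graph of Section 2 has at most $J=n(B+2)^n$ vertices, and its edge weights have absolute value at most $D=B+2W$. If some path shows that $g_B\ne g$, then one of length $O(J^2D)$ does. Indeed, either a simple path suffices, or we can follow a simple path to a simple negative cycle and traverse that cycle $JD+1$ times.

Such a path can be guessed step by step, storing only its current vertex, length and weight. This takes exponential space. Savitch's theorem then places determinizability in EXPSPACE. ∎

The exact complexity remains open, between the PSPACE lower bound of [1] and EXPSPACE.
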